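# Elliptic algebras are noetherian: noncommutative projective spaces and their moduli

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every Feigin–Odesskii elliptic algebra $Q_{n,k}(E,\tau)$ becomes a skew polynomial ring after extending scalars to a suitable division ring. It follows that, for all parameters, it is a noetherian Artin–Schelter regular domain with the Hilbert series of a polynomial ring, and that it is finite over its centre when $\tau$ is torsion. The statement on Hilbert series was conjectured by Odesskii. We deduce that the Behrend–Noohi stack of stable graded algebras has open substacks of finite type parametrizing noncommutative projective spaces of arbitrarily large dimension.

## 1. Introduction

Behrend and Noohi [BN] construct a stack $\mathcal X^s$ (their $\tilde X^s$) of stable graded algebras with given Hilbert function. They expect that, for interesting Hilbert functions, it has a substack of finite type that is determined by a finite truncation and parametrizes noncommutative projective schemes in the sense of Artin–Zhang [AZ]. They identify the lack of persistence theorems as the obstacle.

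The basic case is the Hilbert function of $\mathbb P^{n-1}$, and the principal candidates are the elliptic algebras introduced by Feigin and Odesskii in 1989 [OF1]. Let $e(z)=e^{2\pi iz}$, let $\Lambda=\mathbb Z+\mathbb Z\eta$ with $\operatorname{Im}\eta>0$, and let $E=\mathbb C/\Lambda$. Fix coprime integers $n>k\ge1$. Put
$$\theta(z)=\theta(z|\eta)=\sum_{m\in\mathbb Z}(-1)^m e\big((m-\tfrac12)z+\tfrac12m(m-1)\eta\big),$$
$$\theta_a(z)=e\big((a+\tfrac n2)z+\tfrac a{2n}+\tfrac{a^2\eta}{2n}\big)\,\theta(nz+a\eta\,|\,n\eta)\qquad(a\in\mathbb Z/n).$$
Up to a common constant, these are the functions $\theta_a$ of [CKS1]. Let $V$ have basis $x_i$, $i\in\mathbb Z/n$. For $n\tau\notin\Lambda$, the algebra $Q=Q_{n,k}(E,\tau)$ is $TV/(R)$, where $R$ is spanned by
$$r_{ij}=\sum_{r\in\mathbb Z/n}\frac{\theta_{j-i+(k-1)r}(0)}{\theta_{j-i-r}(-\tau)\,\theta_{kr}(\tau)}\;x_{j-r}\otimes x_{i+r}.\tag{1.1}$$
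At the excluded values of $\tau$ the family extends by twists of the polynomial ring [CKS1], which are well understood. Throughout, $h=n\tau\notin\Lambda$.

### Previous results

Odesskii conjectured that $Q$ has Hilbert series $(1-t)^{-n}$ for every $\tau$ ([Od, §3]; see [CKS1, §1.3]).

- For $k=1$, Tate and Van den Bergh [TV] proved this, and showed that $Q$ is a noetherian regular domain. For $k=n-1$, $Q$ is a polynomial ring [CKS1].
- For general $k$, Chirvasitu, Kanda and Smith [CKS2] obtained the Hilbert series and Koszulity for non-torsion $\tau$. They obtained Artin–Schelter regularity outside a countable set of $\tau$.
- On the moduli side, Behrend and Hwang [BH] treated stability for $n=3$. Pym and Schedler [PS] showed that, for odd $n$, the $Q_{n,1}$ form an open family of quadratic Calabi–Yau algebras. Matviichuk, Pym and Schedler [MPS] described the deformations of generic corank-one toric algebras, among which elliptic algebras occur.

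Torsion points are Zariski dense, so [CKS2] does not give a flat family over any open set of parameters. To my knowledge, for $1<k<n-1$ it was also open whether $Q$ is noetherian or a domain.

### New results

**Theorem A.** *There are a division $\mathbb C$-algebra $D$, a skew polynomial ring $S=D[Z_1,\dots,Z_n;\sigma_1,\dots,\sigma_n]$ in commuting variables, and a graded embedding $Q\subset S$, such that the multiplication maps $Q\otimes_{\mathbb C}D\to S$ and $D\otimes_{\mathbb C}Q\to S$ are bijective.*

**Theorem B.** *For all $n,k,E,\tau$:*

1. *$Q$ is Koszul with Hilbert series $(1-t)^{-n}$.*
2. *$Q$ is a noetherian domain, and $Q\otimes C$ is noetherian for every commutative noetherian $\mathbb C$-algebra $C$.*
3. *$Q$ is Artin–Schelter regular of dimension $n$, Auslander regular, Cohen–Macaulay and Calabi–Yau.*
4. *If $\tau$ is torsion in $E$, then $Q$ is a finite module over its centre.*

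By [AZ, Theorem 8.1], $\operatorname{Proj}Q$ is therefore a noncommutative projective scheme whose twisting sheaves have the same cohomology as on $\mathbb P^{n-1}$.

**Theorem C.** *Consider the stacks of [BN] for the Hilbert function of $\mathbb P^{n-1}$.*

1. *Every $Q$ is $q$-semistable for all $q\ge2$. If $\operatorname{Aut}_{\rm gr}(Q)/\mathbb C^\times$ is finite, then $Q$ is $q$-stable for all $q\ge2$.*
2. *Suppose $2(k+1)\not\equiv0\pmod n$. There is a nonempty open substack $\mathcal U\subset\mathcal X^s$, whose $\mathbb C$-points are algebras $Q_{n,k}(E,\tau)$, such that truncation $\mathcal U\to\mathcal X^s_{\le q}$ is an open immersion for every $q\ge3$. It is a smooth separated Deligne–Mumford stack of finite type and dimension $2$, with quasi-projective coarse space.*

This confirms the expectation of Behrend and Noohi for $n=3$ and every $n\ge5$. We make no claim that all of $\mathcal X^s$ is of finite type.

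### Method

We start from the realization of $V$ by theta functions of several variables [Od, OF2]. Odesskii and Feigin use it to map $Q$ to algebras with multi-term exchange relations [OF2, §2]. We map $Q$ instead to difference operators, whose coefficients are modelled on those of [GKLO]. The main new step is to insert auxiliary variables so that a quantum determinant can be shown to be nonzero for every $\tau$.

We write $[\,\cdot\,]$ for the indicator of a condition, and $W_m=\bigcap_{a+b=m-2}V^{\otimes a}\otimes R\otimes V^{\otimes b}$. We use two earlier results about $Q$.

- **(I)** If $\tau$ is not torsion, then $W_n\neq0$ [CKS2, Theorem 1.2].
- **(II)** The isomorphism class of $Q$ is invariant under the usual action of $SL_2(\mathbb Z)$ on $(\tau,\eta)$ [CKS3, Theorem 1.1].

## 2. Descent from a skew polynomial ring

Let $D$ be any division $\mathbb C$-algebra. Let $S=D[Z_1,\dots,Z_n;\sigma_1,\dots,\sigma_n]$, where the $Z_a$ commute and $Z_ad=\sigma_a(d)Z_a$ for commuting automorphisms $\sigma_a$. Let $\mathcal T_m$ be the $m$-th tensor power of $S_1$ over $D$. The words in the $Z_a$ form a basis of $\mathcal T_m$ on either side. Thus $\mathcal T_m=U^{\otimes m}\otimes_{\mathbb C}D$, where $U=\bigoplus\mathbb CZ_a$. The kernel of $\mathcal T_2\to S_2$ is the sub-bimodule $\Lambda^2U\otimes D$.

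**Lemma 2.1.** *Let $\rho:V\to S_1$ be linear. Suppose $\rho^{\otimes n}(w)$ is nonzero and alternating for some $w\in V^{\otimes n}$. Then the $\rho(x_i)$ form both a left and a right $D$-basis of $S_1$.*

*Proof.* Put $L=\rho(V)D$. The right subspace $L\otimes_D\mathcal T_{n-1}$ contains $\rho^{\otimes n}(w)$. Hence it contains $\sum_\pi\operatorname{sgn}(\pi)Z_{\pi(1)}\otimes\dots\otimes Z_{\pi(n)}$. Taking coefficients of words in the last $n-1$ positions shows that every $Z_a$ lies in $L$. The other side is symmetric. ∎

**Proposition 2.2.** *Suppose the $\rho(x_i)$ form a left and a right basis of $S_1$. Let $R\subset V\otimes V$ be any subspace of dimension at least $\binom n2$ that maps to zero in $S_2$, and put $A=TV/(R)$. Then $A\otimes D\cong S\cong D\otimes A$ by multiplication. Moreover, $A$ is a Koszul noetherian domain with Hilbert series $(1-t)^{-n}$. It is Artin–Schelter regular of dimension $n$, Auslander regular and Cohen–Macaulay.*

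*Proof.* By induction on $m$, $\rho$ induces isomorphisms $V^{\otimes m}\otimes D\to\mathcal T_m$. They send
$$V^{\otimes a}\otimes R\otimes V^{\otimes b}\otimes D\quad\text{into}\quad U^{\otimes a}\otimes\Lambda^2U\otimes U^{\otimes b}\otimes D,$$
and hence onto it, by dimension. Taking quotients gives $A\otimes D\cong S$. Symmetrically, $D\otimes A\cong S$.

Extension of scalars preserves sums and intersections. So the subspaces $V^{\otimes a}\otimes R\otimes V^{\otimes b}$ generate the same lattice, with the same dimensions, as for a polynomial ring. By the distributivity criterion [PP, Chapter 2, Theorem 4.1], $A$ is Koszul. It has the stated Hilbert series, and $\dim W_m=\binom nm$, so its global dimension is $n$. Since $S$ is a noetherian domain and is free over $A$ on both sides, $A$ is a noetherian domain.

Let $M\ne0$ be a finitely generated graded right $A$-module of GK dimension $\delta$, and put $N=M\otimes_AS$. The Hilbert function of $N$ over $D$ is that of $M$. Also
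$$\operatorname{Ext}^i_S(N,S)=S\otimes_A\operatorname{Ext}^i_A(M,A)=D\otimes\operatorname{Ext}^i_A(M,A).$$

Write $N$ as a quotient of a free module and filter it by lexicographic leading multidegree. Then $\operatorname{gr}N$ is a finitely generated $\mathbb Z^n$-graded $S$-module with the same Hilbert function. A multigraded free resolution of $\operatorname{gr}N$ lifts to a filtered resolution of $N$. The filtrations are finite in each degree, so the Hilbert function of $\operatorname{Ext}^i_S(N,S)$ is bounded by that of $\operatorname{Ext}^i_S(\operatorname{gr}N,S)$.

Multigraded right ideals of $S$ are monomial. Hence $\operatorname{gr}N$ has a finite filtration by shifts of modules $S/(Z_a:a\in I)$ with $|I|\ge n-\delta$. By the Koszul complex, such a module has only $\operatorname{Ext}^{|I|}$, and this has the same Hilbert series up to shift. Therefore
$$\operatorname{Ext}^i_A(M,A)=0\ \ (i<n-\delta),\qquad \operatorname{GKdim}\operatorname{Ext}^i_A(M,A)\le n-i.\tag{2.1}$$
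A finite free resolution of $M$ gives
$$\sum_i(-1)^iH_{\operatorname{Ext}^i(M,A)}(t)=(-t)^{-n}H_M(t^{-1}).\tag{2.2}$$
The right side is nonzero and has a pole of order $\delta$ at $t=1$. So $\operatorname{Ext}^{n-\delta}_A(M,A)\ne0$, which is the Cohen–Macaulay property.

The same holds for left modules. Then (2.1) gives the Auslander condition for graded modules, which suffices by [Le, §3]. Taking $M=\mathbb C$ in (2.1) and (2.2) gives Artin–Schelter regularity. ∎

## 3. Realizing the relations by theta functions

The function $\theta$ is odd and has simple zeros exactly on $\Lambda$. With $\{a,b\}=\theta(a+b)\theta(a-b)$, it satisfies Weierstrass's identity
$$\{z,a\}\{b,c\}+\{z,b\}\{c,a\}+\{z,c\}\{a,b\}=0.\tag{3.1}$$
Put $K(d,d')=\theta(d'-d)/(\theta(d)\theta(d'))$. For $0<\operatorname{Im}d,\operatorname{Im}d'<\operatorname{Im}\eta$, Kronecker's expansion [We, Chapter VIII] reads
$$K(d,d')=c_\eta\sum_{u,v\in\mathbb Z}\big([u>0]-[v>0]\big)\,e(ud+vd'-uv\eta),\qquad c_\eta\ne0.\tag{3.2}$$
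By the definition of $\theta_a$,
$$\frac{\theta_{a+b}((d-d')/n)}{\theta_a(d/n)\,\theta_b(-d'/n)}=e\Big(\frac{bd-ad'+ab\eta}n\Big)K(d+a\eta,\,d'-b\eta\,|\,n\eta).$$
Expand the right side by (3.2), choosing $0\le a<n$ and $-n<b\le0$, and put $\alpha=b+nu$, $\beta=-a+nv$. Let $k'\in\{1,\dots,n-1\}$ be the inverse of $k$ modulo $n$. Taking $a\equiv j-i-r$ and $b\equiv kr$, we find that
$$r_{ij}(d,d')=\sum_{k'\alpha-\beta\equiv j-i}\big([\alpha>0]-[\beta>0]\big)\,e\Big(\frac{\alpha d+\beta d'-\alpha\beta\eta}n\Big)\,x_{i-\beta}\otimes x_{j+\beta}\tag{3.3}$$
continues meromorphically in $d,d'$, and that $r_{ij}=c_{n\eta}\,r_{ij}(-h,-h)$.

Now let $y=(y_0,\dots,y_{P+1})$ and $y'=(y'_0,\dots,y'_{P+1})$, and put $d=y-y'$. Let $s_t$ interchange $y_l$ and $y'_l$ for all $l\le t$. On functions $F(y,y')$ define
$$\mathcal RF=\sum_{t=0}^PK(d_t,d_{t+1})\,s_tF.$$

A **realization of length $P$** is a family of entire functions $f_i(y)$, $i\in\mathbb Z/n$, such that $\mathcal R(f_i\otimes f_j)$ is the image of $c_\eta\,r_{ij}(d_0,d_{P+1})$ under $x_a\otimes x_b\mapsto f_a(y)f_b(y')$. This notion does not involve $\tau$.

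Write $n/k=n_1-1/(n_2-\dots-1/n_p)$ with all $n_t\ge2$. For sequences indexed by $0,\dots,p+1$, put
$$(Ly)_t=n_ty_t-y_{t-1}-y_{t+1}\quad(1\le t\le p),\qquad\langle m,y\rangle=\sum_{t=1}^pm_t(Ly)_t.$$
The kernel of $L$ is spanned by the integer sequences $\mathbf k=(n,k,\dots,1,0)$ and $\mathbf l=(0,1,\dots,k',n)$, and $\mathbf l\equiv k'\mathbf k\pmod n$. On sequences vanishing at both ends, $\langle\,,\rangle$ is symmetric and positive definite, of determinant $n$.

Let $\mathcal P_i$ be the set of $m\in-\frac in\mathbf k+\mathbb Z^{p+2}$ with $m_0=m_{p+1}=0$, and put
$$\vartheta_i(y)=\sum_{m\in\mathcal P_i}e\big(\tfrac\eta2\langle m,m\rangle+\langle m,y\rangle\big).$$
For any fixed $y_0,y_{p+1}$ these functions are linearly independent, since their Fourier supports are disjoint.

The next statement is a form of an identity of Odesskii [Od]; for $p=1$ see also [FP]. We give a proof by indefinite theta series, in the spirit of [Po].

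**Proposition 3.1.** *The $\vartheta_i$ form a realization of length $p$.*

*Proof.* We may assume $0<\operatorname{Im}d_t<\operatorname{Im}\eta$ for all $t$. Let $d^{\le t}$ be $d$ with its entries after position $t$ replaced by zero. The $t$-th term of $c_\eta^{-1}\mathcal R(\vartheta_i\otimes\vartheta_j)$ is the absolutely convergent sum of $([u>0]-[v>0])\,e(\Phi)$ over $(m,m',u,v)\in\mathcal P_i\times\mathcal P_j\times\mathbb Z^2$, where
$$\Phi=\tfrac\eta2\big(\langle m,m\rangle+\langle m',m'\rangle\big)-uv\eta+\langle m,y\rangle+\langle m',y'\rangle+\langle m'-m,d^{\le t}\rangle+ud_t+vd_{t+1}.$$

We change variables. There are unique $a=\alpha\mathbf l/n$ and $b=\beta\mathbf k/n$ such that $g=m'-m+a-b$ has $g_t=-v$ and $g_{t+1}=u$. Since $Lg$ is integral, so is $g$. Thus $\alpha=g_{p+1}$ and $\beta=-g_0$ are integers, and $k'\alpha-\beta\equiv j-i$.

Let $M$ equal $m'+a$ in positions $\le t$ and $m+b$ in positions $>t$. Put $M'=m+m'-M$. These formulas can be inverted, and give a bijection onto the set of $(\alpha,\beta,M,M')$ with
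$$k'\alpha-\beta\equiv j-i,\qquad M\in\mathcal P_{i-\beta},\qquad M'\in\mathcal P_{j+\beta}.$$
Put $\Delta=M'-M$ and $N=\Delta+a+b$. Then $v=N_t$ and $u=N_{t+1}$, while $N_0=\beta$ and $N_{p+1}=\alpha$.

Comparing coefficients of each $d_l$, using $La=Lb=0$, gives
$$\langle m'-m,d^{\le t}\rangle+ud_t+vd_{t+1}=\langle M-m,d\rangle+(\alpha d_0+\beta d_{p+1})/n.$$
Next, $m'-m$ equals $-(\Delta+2a)$ in positions $\le t$ and $\Delta+2b$ afterwards. Hence
$$\begin{aligned}
\tfrac14\big(\langle m'-m,m'-m\rangle-\langle\Delta,\Delta\rangle\big)
&=a_{t+1}(\Delta_t+a_t)+b_t(\Delta_{t+1}+b_{t+1})\\
&\quad+\tfrac12\Delta_t\Delta_{t+1}+\tfrac12(\Delta_t+2a_t)(\Delta_{t+1}+2b_{t+1})\\
&=N_tN_{t+1}+a_tb_{t+1}-a_{t+1}b_t\\
&=uv-\alpha\beta/n.
\end{aligned}$$
The last step uses that the Wronskian $a_tb_{t+1}-a_{t+1}b_t$ is independent of $t$. As $m+m'=M+M'$, we obtain
$$\Phi=\tfrac\eta2\big(\langle M,M\rangle+\langle M',M'\rangle\big)+\langle M,y\rangle+\langle M',y'\rangle+(\alpha d_0+\beta d_{p+1}-\alpha\beta\eta)/n.$$
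This does not depend on $t$. Summing over $t$, the factors $[N_{t+1}>0]-[N_t>0]$ telescope to $[\alpha>0]-[\beta>0]$. The result is the image of (3.3). ∎

**Lemma 3.2 (inserting a variable).** *Let $x,u$ be adjacent variables of a realization, and let $\xi\in\mathbb C$. Insert a new variable $v$ between them, and multiply every $f_i$ by $\theta(x+u-v-\xi)$. The result is a realization.*

*Proof.* Translating $v$, we may take $\xi=0$. The product $\theta(x+u-v)\theta(x'+u'-v')$ is fixed by each $s_t$ that interchanges all or none of the three variables. The two remaining $s_t$ act identically on functions not involving $v,v'$. So, with $d=x-x'$, $\delta=v-v'$ and $d'=u-u'$, it suffices to show
$$\begin{aligned}
&K(d,\delta)\,\theta(x'+u-v)\theta(x+u'-v')+K(\delta,d')\,\theta(x'+u-v')\theta(x+u'-v)\\
&\qquad=K(d,d')\,\theta(x+u-v)\theta(x'+u'-v').
\end{aligned}$$
This is (3.1) with $2z=x+x'+u+u'-v-v'$, $2a=d+d'-\delta$, $2b=-d+d'-\delta$ and $2c=-d+d'+\delta$. ∎

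## 4. Difference operators

Fix a realization $(f_i)$ of length $P$. Take variables $y_0$, $y_{P+1}$ and $y_{t,a}$, for $1\le t\le P$ and $1\le a\le n$. We call $t$ the *level*. Let $\Gamma$ be the free abelian group on $T_0$, $T_{P+1}$ and the $T_{t,a}$. Each generator acts on functions by adding $h$ to its variable.

Let $\mathcal M$ be a $\Gamma$-stable field of meromorphic functions containing all coefficients below. Put $Z_a=T_{1,a}$, and let $\Gamma'$ be generated by the other generators. The iterated skew Laurent ring $\mathcal M\rtimes\Gamma'$ is a noetherian domain. Let $D$ be its division ring of fractions, and let $S$ be the skew polynomial ring over $D$ in $Z_1,\dots,Z_n$.

For $I=(a_1,\dots,a_P)\in\{1,\dots,n\}^P$ put
$$y_I=(y_0,y_{1,a_1},\dots,y_{P,a_P},y_{P+1}),\qquad T_I=T_0T_{1,a_1}\cdots T_{P,a_P}T_{P+1},$$
$$c_I=\frac{\prod_{t=1}^{P-1}\prod_{b\ne a_{t+1}}\theta(y_{t,a_t}-y_{t+1,b})}{\prod_{t=1}^{P}\prod_{b\ne a_t}\theta(y_{t,a_t}-y_{t,b})}.$$
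Define
$$\rho_a(f)=\sum_{I:\,a_1=a}f(y_I)\,c_IT_I\in DZ_a,\qquad\rho(x_i)=\sum_a\rho_a(f_i)\in S_1.$$
With $J=(b_1,\dots,b_P)$, put
$$\Psi_{ab}(F)=\sum_{a_1=a,\ b_1=b}F(y_I,T_Iy_J)\,c_I\,T_I(c_J)\,T_IT_J.$$
Then $\Psi_{ab}(f\otimes f')=\rho_a(f)\rho_b(f')$. Finally, let $g_{ab}=K(-h,y_{1,a}-y_{1,b})$ for $a\ne b$, and $g_{aa}=0$.

**Proposition 4.1.** *For entire $F$,*
$$\Psi_{ab}(\mathcal RF)=g_{ab}\Psi_{ab}(s_0F)-g_{ba}\Psi_{ba}(s_0F).\tag{4.1}$$
*In particular, $\rho$ extends to a homomorphism $Q\to S$.*

*Proof.* Encode $(I,J)$ by the sequence $\sigma$ of *states* $\sigma_t=(a_t,b_t)$, and write $\bar\sigma_t=(b_t,a_t)$. Call $\sigma_t$ *diagonal* if $a_t=b_t$. Levels $0$ and $P+1$ count as diagonal.

At the point $(y_I,T_Iy_J)$ we have $d_t=-h$ if $\sigma_t$ is diagonal, and $d_t=y_{t,a_t}-y_{t,b_t}$ otherwise. Put
$$g(\sigma_t)=K(-h,d_t)=-\frac{\theta(d_t+h)}{\theta(h)\theta(d_t)}.$$
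This vanishes on diagonal states. Factor the weight as
$$\omega(\sigma)=c_IT_I(c_J)=\prod_{t=1}^P\alpha(\sigma_t)\prod_{t=0}^P\beta(\sigma_t,\sigma_{t+1}).$$
Here $\alpha$ collects the denominators at one level, $\beta$ collects the numerators joining two levels, and $\beta=1$ for $t=0,P$. We claim that
$$\alpha(\sigma_t)g(\sigma_t)=\alpha(\bar\sigma_t)g(\bar\sigma_t),\tag{4.2}$$
$$K(d_t,d_{t+1})\,\beta(\sigma_t,\sigma_{t+1})=g(\sigma_{t+1})\,\beta(\sigma_t,\bar\sigma_{t+1})-g(\sigma_t)\,\beta(\bar\sigma_t,\sigma_{t+1}).\tag{4.3}$$

For non-diagonal $\sigma_t$, the factor $\alpha(\sigma_t)$ is $\theta(d_t)/\theta(d_t+h)$ times an expression symmetric in $a_t,b_t$. This gives (4.2).

For (4.3), let $x,x'$ be the level-$t$ coordinates of $y_I$ and $T_Iy_J$, and let $u,u'$ be the level-$(t+1)$ coordinates. If $\sigma_{t+1}$ is diagonal, then $\beta$ is symmetric in $x,x'$. Otherwise, for $t\ge1$, $\beta$ equals
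$$\theta(x-u')\,\theta(x'-u-h)$$
times a factor unchanged by reversing either state. When $\sigma_t$ is diagonal we have $x'=x+h$, and this expression is symmetric in $u,u'$.

Thus, if either state is diagonal, the three values of $\beta$ in (4.3) coincide, and (4.3) follows from the antisymmetry of $K$. If neither is diagonal, (4.3) is (3.1) with
$$2z=x+x'-u-u'-h,\quad 2a=d_t+d_{t+1}+h,\quad 2b=d_t-d_{t+1}+h,\quad 2c=-d_t+d_{t+1}+h.$$

Now let $F_t(\sigma)=(s_tF)(y_I,T_Iy_J)$. By (4.3),
$$\omega(\sigma)K(d_t,d_{t+1})F_t(\sigma)=C_t^+(\sigma)-C_t^-(\sigma).$$
Here $C_t^+$ is obtained from $\omega F_t$ by replacing $\beta(\sigma_t,\sigma_{t+1})$ with $g(\sigma_{t+1})\beta(\sigma_t,\bar\sigma_{t+1})$. Likewise $C^-_t$ is obtained by replacing it with $g(\sigma_t)\beta(\bar\sigma_t,\sigma_{t+1})$. In particular $C_0^-=C_P^+=0$.

Let $\sigma^t$ be $\sigma$ with its $t$-th state reversed. If $\sigma_t$ is not diagonal, then $F_t(\sigma)=F_{t-1}(\sigma^t)$, so (4.2) gives
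$$C^-_t(\sigma)=C^+_{t-1}(\sigma^t).$$
If $\sigma_t$ is diagonal, both sides vanish. Reversing a state does not change $T_IT_J$. So in the sum over all $t$ and all $\sigma$ with $\sigma_1=(a,b)$, everything cancels except the terms $C_0^+(\sigma)-C_0^+(\sigma^1)$. Since $C_0^+=g(\sigma_1)\,\omega F_0$, this is (4.1).

Summing (4.1) over $a,b$ gives zero. Take $F=f_i\otimes f_j$. As $d_0=d_{P+1}=-h$, this says that $\rho$ kills $r_{ij}$. ∎

## 5. Proofs of Theorems A and B

### Proof of Theorem A

**Step 1: choosing the realization.** Choose non-torsion points $\tau_\nu\to\tau$. By (I), choose unit vectors $w_\nu\in W_n(\tau_\nu)$. After passing to a subsequence,
$$w_\nu\to w=\sum w_{i_1\dots i_n}\,x_{i_1}\otimes\dots\otimes x_{i_n}\ne0.$$
By the linear independence of the $\vartheta_i$, the function
$$\Theta(\xi)=\sum w_{i_1\dots i_n}\prod_{a=1}^n\vartheta_{i_a}\big((a-1)h,\ \xi_{1,a},\dots,\xi_{p,a},\ (a-1)h\big)$$
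is not identically zero. Fix numbers $\xi_{t,a}$, pairwise incongruent modulo $\Lambda+\mathbb Zh$, with $\Theta(\xi)\ne0$.

For each $1\le t<p$, insert $n$ variables $v_{t,1},\dots,v_{t,n}$ between $y_t$ and $y_{t+1}$, and put $v_{t,0}=y_t$. By Proposition 3.1 and Lemma 3.2,
$$f_i=\vartheta_i(y)\prod_{t=1}^{p-1}\prod_{j=1}^n\theta\big(v_{t,j-1}-v_{t,j}+y_{t+1}-\xi_{t+1,j}\big)\tag{5.1}$$
is a realization, of length $P=p+n(p-1)$. Let $\rho$ be the associated map. Multiplication identifies the components of $\rho^{\otimes n}(w)$ with the difference operators
$$\Omega_{a_1\dots a_n}=\sum w_{i_1\dots i_n}\,\rho_{a_1}(f_{i_1})\cdots\rho_{a_n}(f_{i_n}).$$

**Step 2: $\rho^{\otimes n}(w)$ is alternating.** This holds for $(w_\nu,\tau_\nu)$, with the same functions $f_i$, by Proposition 4.1. Away from their poles, the coefficients of $\Omega_{a_1\dots a_n}$ depend continuously on $(w,\tau)$. So it holds in the limit.

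**Step 3: $\Omega_{12\dots n}\ne0$.** Consider the coefficient of $T_0^nT_{P+1}^n\prod_{l,a}T_{l,a}$. It is a sum over choices of one permutation $\pi$ at each level, where the $a$-th factor of the product uses the index $\pi(a)$. At level $1$ the permutation is the identity.

Suppose two adjacent levels have variables $(x_a)$, $(u_a)$ and permutations $\pi$, $\pi'$. The numerators of the $c_I$ joining them contribute
$$\prod_{a\ne b}\theta\big(x_{\pi(a)}-u_{\pi'(b)}-h[b<a]\big).\tag{5.2}$$

Specialize the variables as follows:

- the two boundary variables are $0$;
- the $a$-th variable at the level of $y_t$ is $\xi_{t,a}$;
- the $a$-th variable at the level of $v_{t,j}$ is $\xi_{t,a}-h\min(j,a)$.

No denominator vanishes. We show, from left to right, that in a nonzero term every permutation is the identity.

Suppose this holds at the level of $v_{t,j-1}$, and let $\pi$ be the permutation at $v_{t,j}$. If $b=\pi^{-1}(a)\ne a$, then (5.2) contains the factor $\theta(h[a\ge j]-h[b<a])$. Non-vanishing therefore forces $\pi^{-1}(a)\le a$ for $a<j$, and $\pi^{-1}(a)\ge a$ for $a\ge j$. So $\pi$ is the identity.

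Suppose next that it holds at $v_{t,0},\dots,v_{t,n}$, and let $\pi$ be the permutation at $y_{t+1}$. The factors inserted in (5.1) become
$$\theta\big(h[a\ge j]+\xi_{t+1,\pi(a)}-\xi_{t+1,j}\big)\qquad(1\le a,j\le n).$$
Taking $j=\pi(a)$ forces $\pi(a)\le a$ for every $a$. So $\pi$ is again the identity.

One term remains. It is $\Theta(\xi)$ times powers of $\theta(h)$ and of factors $\theta(\xi_{t,a}-\xi_{t',b}+mh)$, where $(t,a)\ne(t',b)$ and $m\in\mathbb Z$. It is nonzero.

By Lemma 2.1, the $\rho(x_i)$ form a left and a right basis of $S_1$.

**Step 4: $\dim R\ge\binom n2$.** The $c_I$ do not involve $y_0$. Hence the $\Psi_{ab}(s_0(f_i\otimes f_j))$ are the components of
$$T_0\rho(x_i)T_0^{-1}\otimes T_0^{-1}\rho(x_j)T_0\in\mathcal T_2.$$
Since $T_0\in D^\times$, these $n^2$ elements form a right basis of $\mathcal T_2$. The map
$$(\psi_{ab})_{a,b}\longmapsto(g_{ab}\psi_{ab}-g_{ba}\psi_{ba})_{a<b}$$
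is a right $D$-linear surjection from $\mathcal T_2$ onto a space of dimension $\binom n2$. By (4.1) it sends this basis to the components with $a<b$ of the $\rho^{\otimes2}(r_{ij})$, up to a nonzero constant. So the $r_{ij}$ span a space of dimension at least $\binom n2$.

Proposition 2.2 now proves Theorem A. ∎

### Proof of Theorem B

Proposition 2.2 gives everything except the following three assertions.

**Base change.** The coefficients of the $\rho(x_i)$, and the $g_{ab}$, are rational expressions in finitely many theta functions $\phi$ for the lattice $(n\Lambda)^N$, where $N=nP+2$. Let $\mathcal M_0$ be the function field of the abelian variety $(\mathbb C/n\Lambda)^N$. Quasi-periodicity gives
$$\frac{(TT'\phi)\,\phi}{(T\phi)(T'\phi)}\in\mathcal M_0\qquad(T,T'\in\Gamma).$$
So the field generated over $\mathcal M_0$ by the $\phi$ and their translates under the generators of $\Gamma$ is $\Gamma$-stable. Take it as $\mathcal M$.

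This field is finitely generated over $\mathbb C$, so $\mathcal M\otimes C$ is noetherian. Then so are the skew Laurent ring $(\mathcal M\rtimes\Gamma')\otimes C$, its Ore localization $D\otimes C$, and $S\otimes C$. The last ring is free over $Q\otimes C$ on both sides. Hence $Q\otimes C$ is noetherian.

**Torsion points.** A torsion $\tau$ is a rational multiple of a primitive lattice vector. By (II) we may therefore assume $\tau\in\mathbb Q$. Every element of the field $\mathcal M$ just chosen is periodic under $(2n\mathbb Z)^N$. So a subgroup $\Gamma_0\subset\Gamma$ of finite index acts trivially on $\mathcal M$.

Then $\mathcal M\rtimes\Gamma$ is a finite module over the commutative ring $\mathcal M[\Gamma_0]$, and its subring $Q$ satisfies a polynomial identity. A connected graded noetherian PI algebra of finite global dimension is finite over its centre [SZ].

**The Calabi–Yau property.** Let $G\subset GL(V)$ be the finite Heisenberg group generated by $x_i\mapsto x_{i+1}$ and $x_i\mapsto e(i/n)x_i$. It acts irreducibly on $V$ and preserves $R$, by (1.1).

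Since $Q$ is Koszul and regular, $W_n=\mathbb Cw$, and the cyclic shift of $w$ equals $(\nu\otimes1\otimes\dots\otimes1)w$ for a unique $\nu\in GL(V)$. Moreover, $Q$ is Calabi–Yau if $\nu=(-1)^{n-1}$ [BSW, §6].

By uniqueness $\nu$ commutes with $G$. So it is a scalar, necessarily an $n$-th root of unity, and by continuity it is independent of $\tau$. As $\tau\to0$, the element $\tau r_{ij}$ with $i\ne j$ tends to a nonzero multiple of $x_j\otimes x_i-x_i\otimes x_j$. Hence $W_n\to\Lambda^nV$, and $\nu=(-1)^{n-1}$. ∎

## 6. Proof of Theorem C

### Stability

For an algebra $A$ generated in degree one, $q$-(semi)stability is tested on filtrations of $A_1$ [BN, §§3.4–3.5]. The inequality tested is the Hilbert–Mumford inequality for the point $[A_1^{\otimes q}\to A_q]$ of a Grassmannian, under $SL(A_1)$.

For $Q$ this point is fixed by $G$. Choose a $G$-invariant Hermitian form on $V$. The moment map at the point is a traceless endomorphism of $V$ commuting with $G$, so it vanishes. By Kempf–Ness [KN], the orbit of the Plücker vector is closed. The point is therefore semistable, and it is stable if its stabilizer is finite.

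Since $Q$ is a domain, $R$ consists of the $r\in V\otimes V$ for which $r\otimes V^{\otimes(q-2)}$ vanishes in $Q_q$. So the stabilizer is $\operatorname{Aut}_{\rm gr}(Q)\cap SL(V)$. This proves part 1.

### A toric degeneration

For part 2 we bound deformations by degenerating to a toric algebra, following the approach of [MPS]. Put $s=k'+1$. The hypothesis says that $2s\not\equiv0\pmod n$.

Fix $\tau_0$ with $\operatorname{Im}\tau_0<0$, and put $\epsilon=e(\eta/n)$. By (3.3), $r_{ij}(-h,-h)$ is holomorphic in $(\epsilon,\tau)$ near $(0,\tau_0)$. For $i\ne j$, its terms with $\alpha\beta=0$ give the relation
$$x_ix_j=e(\lambda_{ij}\tau)\,x_jx_i,\qquad\lambda_{ij}=\overline{j-i}+\overline{k(j-i)}-n.$$
The bar denotes the least nonnegative residue modulo $n$. With $\lambda_{ii}=0$, the matrix $\lambda$ is skew-symmetric. Since $\dim R=\binom n2$, the family of relation spaces extends holomorphically to $\epsilon=0$. Let $B$ be the algebra at $(0,\tau_0)$.

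The terms linear in $\epsilon$ have $(\alpha,\beta)=\pm(1,-1)$. So to first order only the relations for the $n$ pairs $\{l,l+s\}$ change. Each acquires a nonzero multiple of $\epsilon\,x_{l+1}x_{l+k'}$. Writing $\delta_i$ for the standard basis of $\mathbb Z^{\mathbb Z/n}$, this term has torus weight
$$\mathbf u_l=\delta_{l+1}+\delta_{l+k'}-\delta_l-\delta_{l+s}.$$
The polynomial $(1-z)(1-z^{k'})$ vanishes at no $n$-th root of unity except $1$. Hence the $\mathbf u_l$ span the hyperplane of vectors with sum zero, and their only linear relation is $\sum\mathbf u_l=0$.

We recall the Koszul complex computing the Hochschild cohomology of $B$ [MPS, §2]. Its weight-$\mathbf w$ part vanishes unless all $\mathbf w_i\ge-1$. In that case put $N=\{i:\mathbf w_i=-1\}$. The weight-$\mathbf w$ part is then free of rank one over the exterior algebra on the $x_i\partial_i$ with $i\notin N$, on a generator of degree $|N|$. Its differential is exterior multiplication by
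$$\sum_{i\notin N}\big(1-e(-\tau_0(\lambda\mathbf w)_i)\big)\,x_i\partial_i.\tag{6.1}$$
So $\mathbf w$ contributes to cohomology exactly when $\lambda\mathbf w$ is supported on $N$. The graded cohomology $HH_{\rm gr}$ consists of the weights with sum zero.

**Lemma 6.1.** *The nonzero contributing weights with sum zero and $|N|\le2$ are exactly the $\mathbf u_l$. Moreover, $\lambda\mathbf u_l=n(\delta_{l+s}-\delta_l)$.*

*Proof.* Let $\varphi(0)=0$, and $\varphi(m)=\overline m/n-\frac12$ for $m\not\equiv0$. Then $f=\lambda\mathbf w/n$ equals $f_1+f_2$, where
$$f_1(i)=\sum_j\varphi(j-i)\mathbf w_j,\qquad f_2(i)=\sum_j\varphi(k(j-i))\mathbf w_j.$$
These functions have sum zero and satisfy
$$f_1(i+1)-f_1(i)=\tfrac12(\mathbf w_i+\mathbf w_{i+1}),\qquad f_2(i+k')-f_2(i)=\tfrac12(\mathbf w_i+\mathbf w_{i+k'}).\tag{6.2}$$
For $\mathbf w=\mathbf u_l$ this gives $f_1,f_2=\frac12(\delta_{l+s}-\delta_l)\pm\frac12(\delta_{l+k'}-\delta_{l+1})$, which proves the formula.

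Conversely, let $\mathbf w$ be such a contributing weight. If $f=0$, compute $f_1(i+s)-f_1(i)$ from (6.2) in two ways. This gives $\mathbf w_{i+s}=\mathbf w_i$. Then the nonempty set $N$ is invariant under translation by $s$, contradicting $2s\not\equiv0$.

So $N=\{i,j\}$ and $f=c(\delta_i-\delta_j)$ with $c>0$. Write $\mathbf w=\delta_a+\delta_b-\delta_i-\delta_j$, where possibly $a=b$. By (6.2), both $f_\nu+\mathbf w/2$ are constant modulo $\mathbb Z$. Hence so is $f$, and $c$ is an integer.

Give $\mathbb Z/n$ the two cyclic orders with steps $1$ and $k'$, and write $(\cdot,\cdot)_\nu$ for open arcs. By (6.2),
$$f_\nu(j)-f_\nu(i)=-1+[a\in(i,j)_\nu]+[b\in(i,j)_\nu].$$
These two numbers add up to $-2c$. So $c=1$, and neither arc $(i,j)_\nu$ contains $a$ or $b$.

Add opposite constants to $f_1,f_2$ so that $f_\nu(i)=\frac12$. Name $a,b$ so that the first cyclic order is $i,j,a,b$. If $a\ne b$, then $f_2(a)=-f_1(a)=\frac12$, so the second order is $i,j,b,a$. In either case, comparing the sets where $f_1$ and $f_2$ equal $\pm1$ gives
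$$(b,i)_1=(j,b)_2,\qquad(j,a)_1=(a,i)_2.$$

Suppose the first set has $m\ge1$ elements. Then
$$J=\{b,b+1,\dots,b+m\}=\{b,b-k',\dots,b-mk'\}$$
has between $2$ and $n-2$ elements. Such an arc satisfies $|J\setminus(J+k')|=1$ only if $k'\equiv\pm1$. But $k'\equiv-1$ is excluded, and $k'=1$ would give $b-1\in J$. So the first set is empty, and likewise the second. Thus $a=j+1$, $b=j+k'$ and $i=j+s$, that is, $\mathbf w=\mathbf u_j$. ∎

**Lemma 6.2.** *For $\tau=\tau_0$ and small $\epsilon\ne0$, we have $HH^1_{\rm gr}(Q)=\mathbb C$ and $\dim HH^2_{\rm gr}(Q)\le2$.*

*Proof.* By Lemma 6.1, $HH^1_{\rm gr}(B)$ is the $n$-dimensional space of diagonal derivations. The space $HH^2_{\rm gr}(B)$ is the direct sum of the skew-symmetric matrices $\mu$, in weight zero, and $n$ lines $\mathbb C\gamma_l$ of weights $\mathbf u_l$. We normalize so that our first-order deformation has class $\gamma=\sum\gamma_l$.

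By Theorem B, the complexes $\operatorname{Hom}(W_m,Q_m)$ compute $HH_{\rm gr}(Q)$ and form a holomorphic family near $\epsilon=0$. The first-order part of the differential acts on $HH_{\rm gr}(B)$ as the Gerstenhaber bracket $[\gamma,-]$. The cohomology of this bracket bounds the dimensions for small $\epsilon\ne0$. On $HH^1_{\rm gr}(B)$ it has rank $n-1$, the dimension of the span of the $\mathbf u_l$.

Suppose it kills $\mu+\sum b_l\gamma_l$. No $\mathbf u_l$ is a sum of two of the $\mathbf u$'s, so $[\mu,\gamma_l]=0$ for every $l$. This bracket is computed by differentiating (6.1) as $\tau_0\lambda$ moves in the direction $\mu$. Hence $\mu\mathbf u_l$ is supported on $\{l,l+s\}$.

Since $\mathbf u_l^T\mu\mathbf u_l=0$, we get $\mu\mathbf u_l=c_l\lambda\mathbf u_l$ for scalars $c_l$. Now
$$\mathbf u_l^T\lambda\mathbf u_{l+1}=n\big((\mathbf u_l)_{l+1+s}-(\mathbf u_l)_{l+1}\big)<0,$$
so skew-symmetry forces $c_l=c_{l+1}$. Thus $\mu-c_0\lambda$ is skew-symmetric and kills a hyperplane, so it is zero.

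The kernel on $HH^2_{\rm gr}(B)$ therefore has dimension at most $n+1$. Subtracting $n-1$ gives the bound. ∎

### The moduli stack

Let $Y\subset\operatorname{Gr}(\binom n2,V\otimes V)$ be the locally closed subscheme on which the degree-three part of the universal quadratic algebra is locally free of rank $\binom{n+2}3$. Then $[Y/PGL(V)]$ is open in the stack of algebras truncated in degree $3$. It is the locus of algebras generated in degree one with no cubic relations.

Let $Q$ be as in Lemma 6.2. The tangent space of $Y$ at $Q$ is the space of Koszul $2$-cocycles, so it has dimension at most $(n^2-1)+2$. Consider the holomorphic map
$$(g,\epsilon,\tau)\longmapsto gR(\epsilon,\tau)\in Y,\qquad g\in PGL(V).$$
We claim that it is an immersion at $Q$.

The orbit directions form a copy of $\mathfrak{pgl}(V)$, which has no nonzero $G$-invariants. The directions $\partial_\epsilon$ and $\partial_\tau$ are $G$-invariant. They are independent for small $\epsilon$, because at $\epsilon=0$ they are nonzero and involve disjoint sets of torus weights. This proves the claim. So $Y$ is smooth of dimension $n^2+1$ at $Q$, and elliptic algebras fill an analytic neighbourhood of $Q$ in $Y$.

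The points $([\theta_a(0)]_a,[\theta_a(\tau)]_a)$ form a constructible subset of $\mathbb P^{n-1}\times\mathbb P^{n-1}$, since they are parametrized algebraically by a universal elliptic curve with level structure. By (1.1), the algebras isomorphic to some $Q_{n,k}(E,\tau)$ form a constructible subset of $Y$. This subset therefore contains a nonempty invariant Zariski open set $Y^\circ$. We may take $Y^\circ$ smooth of dimension $n^2+1$, with finite stabilizers. Put $\mathcal U=[Y^\circ/PGL(V)]$.

By Theorem B, each graded piece of the universal quadratic algebra $\mathcal Q$ on $Y^\circ$ has constant fibre dimension. As $Y^\circ$ is reduced, each piece is locally free. By part 1, every fibre of $\mathcal Q$ is $q$-stable for every $q\ge2$.

Conversely, take a family in $\mathcal X^s$, or in $\mathcal X^s_{\le q}$ with $q\ge3$, whose degree-three truncation lies in $\mathcal U$. Stable algebras are generated in degree one [BN, §3.4]. So the family is a quotient of the pullback of $\mathcal Q$, or of $\mathcal Q_{\le q}$. The ranks agree, so the quotient map is an isomorphism.

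Hence the preimages of $\mathcal U$ in $\mathcal X^s$ and in each $\mathcal X^s_{\le q}$ are open substacks mapping isomorphically to $\mathcal U$. Finally, $\mathcal X^s_{\le3}$ is a separated Deligne–Mumford stack of finite type with quasi-projective coarse space [BN, §3.4], and $\mathcal U$ inherits these properties. ∎

## References

[AZ] M. Artin, J. J. Zhang, *Noncommutative projective schemes*, Adv. Math. 109 (1994).

[BH] K. Behrend, J. Hwang, *On the stability of regular algebras*, arXiv:1603.00411.

[BN] K. Behrend, B. Noohi, *Moduli of non-commutative polarized schemes*, arXiv:1507.07054.

[BSW] R. Bocklandt, T. Schedler, M. Wemyss, *Superpotentials and higher order derivations*, J. Pure Appl. Algebra 214 (2010).

[CKS1] A. Chirvasitu, R. Kanda, S. P. Smith, *Feigin and Odesskii's elliptic algebras*, J. Algebra (2021), arXiv:1812.09550.

[CKS2] A. Chirvasitu, R. Kanda, S. P. Smith, *Elliptic R-matrices and Feigin and Odesskii's elliptic algebras*, Selecta Math. (2023), arXiv:2006.12283.

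[CKS3] A. Chirvasitu, R. Kanda, S. P. Smith, *Modular properties of elliptic algebras*, Contemp. Math. (2024), arXiv:2108.09143.

[FP] G. Felder, V. Pasquier, *A simple construction of elliptic R-matrices*, arXiv:hep-th/9402011.

[GKLO] A. Gerasimov, S. Kharchev, D. Lebedev, S. Oblezin, *On a class of representations of the Yangian and moduli space of monopoles*, Comm. Math. Phys. 260 (2005).

[KN] G. Kempf, L. Ness, *The length of vectors in representation spaces*, Lecture Notes in Math. 732, Springer, 1979.

[Le] T. Levasseur, *Some properties of non-commutative regular graded rings*, Glasgow Math. J. 34 (1992).

[MPS] M. Matviichuk, B. Pym, T. Schedler, *Creating quantum projective spaces by deforming q-symmetric algebras*, arXiv:2411.10425.

[Od] A. V. Odesskii, *Elliptic algebras*, Russian Math. Surveys 57 (2002).

[OF1] A. V. Odesskii, B. L. Feigin, *Sklyanin's elliptic algebras*, Funct. Anal. Appl. 23 (1989).

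[OF2] A. V. Odesskii, B. L. Feigin, *Functional realization of some elliptic Hamiltonian structures and bosonization of the corresponding quantum algebras*, arXiv:math/9912037.

[Po] A. Polishchuk, *Massey and Fukaya products on elliptic curves*, Adv. Theor. Math. Phys. 4 (2000).

[PP] A. Polishchuk, L. Positselski, *Quadratic Algebras*, AMS, 2005.

[PS] B. Pym, T. Schedler, *Holonomic Poisson manifolds and deformations of elliptic algebras*, arXiv:1707.06035.

[SZ] J. T. Stafford, J. J. Zhang, *Homological properties of (graded) Noetherian PI rings*, J. Algebra 168 (1994).

[TV] J. Tate, M. Van den Bergh, *Homological properties of Sklyanin algebras*, Invent. Math. 124 (1996).

[We] A. Weil, *Elliptic Functions according to Eisenstein and Kronecker*, Springer, 1976.
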